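# DEGENERATE LOCAL COEFFICIENTS AND THE FOURIER TRANSFORMS OF BRAVERMAN–KAZHDAN

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shahidi compared the normalizing factors of Braverman–Kazhdan with the degenerate local coefficients of the doubling method, for unramified characters of the Siegel parabolic subgroups of symplectic and even orthogonal groups. We define degenerate local coefficients for every split group and every pair of parabolic subgroups with a common Levi subgroup. We compute them exactly, for all characters and over all local fields of characteristic zero. The answer is the inverse of the Braverman–Kazhdan factor, multiplied by an explicit elementary factor and by Artin $\gamma$-factors. The Artin representations are the vanishing cohomology of hyperplane sections of varieties of lines on flag varieties. The two normalizations agree, up to an elementary factor, if and only if these representations are zero.

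## Introduction

An intertwining operator between degenerate principal series can be normalized in two ways. Braverman and Kazhdan [BK] multiply it by abelian $\gamma$-factors read off from the dual group, and obtain their Fourier transform. In the doubling method, Lapid and Rallis [LR] require it to preserve a degenerate Whittaker functional, and so divide it by an analogue of the local coefficient of [Sh1].

Shahidi [Sh3, (5.37) and Corollary 6.38] compared the two for unramified characters of the Siegel parabolic subgroups of $Sp_{2n}$ and $O_{2n}$, $n$ even. They agree in the orthogonal case. In the symplectic case they agree once the local coefficient is corrected by a Tate factor at $s+\frac12$.

For Siegel parabolic subgroups much more is known. The ramified coefficients were computed by Sweet, Kudla–Sweet, Ikeda and Kakuhama [Sw, KS, I, K], and a new method is given in [HLSYZ]. Jiang, Luo and Zhang [JLZ] extended Shahidi's comparison to all characters for $p$-adic symplectic groups. The Fourier transforms of general maximal parabolic subgroups are studied in [GHL, Hs], and generalized local coefficients in [DS]. We know of no formula for the coefficients of a general parabolic subgroup.

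The main result of this paper, Theorem 1.9, is such a formula. It holds for any split group, any two parabolic subgroups $P,Q$ with the same Levi subgroup, any character $\chi$ and any local field of characteristic zero. It contains no undetermined constant, and it does not assume uniqueness of degenerate Whittaker functionals. In terms of the Fourier transform $\mathcal F_{Q|P}$ and the functionals $\ell_P,\ell_Q$ it reads
$$\ell_Q\circ\mathcal F_{Q|P}=e\,\chi(m)\prod_\theta\gamma(\tfrac12,\chi^\theta\otimes V_\theta,\psi)\cdot\ell_P ,$$
with $e$, $m$ and the Artin representations $V_\theta$ explicit. The symplectic correction above is the case in which $V_\theta$ comes from a quadric. Already for $G_2$ the representation $V_\theta$ can be non-abelian. We do not treat non-split groups or local fields of positive characteristic.

Section 1 states the theorem. Section 2 obtains a scalar functional equation from Eisenstein series, using the degenerate models of Mœglin–Waldspurger [MW1]. Section 3 treats highly ramified characters, with localized vectors of the kind used in the orbit method (cf. [NV]). Section 4 evaluates the functionals on the basic function, by letting an elliptic curve over a finite field vary; the model for its outcome is the calculation of Jiang–Rallis [JR] for $G_2$. Section 5 finishes the proof by a local–global argument in the spirit of [D1] and [Sh2]. Section 6 returns to the doubling method.

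## 1. The two normalizations

Let $F$ be a local field of characteristic zero and $\psi$ a non-trivial character of $F$. Let $H$ be a split, simply connected semisimple group with a split maximal torus $T$. Other split groups reduce to this case by pulling back. Fix a non-degenerate invariant form $\kappa$ on $\mathfrak h=\mathrm{Lie}(H)$, defined over $\mathbb Q$.

Let $M\supset T$ be a Levi subgroup and $\mathcal P(M)$ the set of parabolic subgroups $Q=MU_Q$. We write $\bar Q$ for the opposite of $Q$, $o_Q$ for the base point of $Q\backslash H$, and $\rho_Q$ for half the sum of the roots in $U_Q$.

Put $\Lambda=X_*(M_{ab})$. The images in $\Lambda$ of the coroots of $U_Q$ generate a free monoid $\Lambda_Q^+$, whose generators we call *simple* for $Q$. Let $\Sigma_Q$ be the set of those images which are indivisible. Every image is a multiple of an element of $\Sigma_Q$, and every element of $\Sigma_Q$ is simple for some member of $\mathcal P(M)$.

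For a quasi-character $\chi$ of $M_{ab}(F)$ put $\chi^\lambda=\chi\circ\lambda$. Let $I_Q(\chi)$ be the smooth normalized induced representation, with action $\pi$, and let
$$J_{Q|P}\varphi(g)=\int_{(U_Q\cap U_{\bar P})(F)}\varphi(ug)\,du\qquad(\varphi\in I_P(\chi)).$$

**The normalization of Braverman–Kazhdan.** Decompose $\hat{\mathfrak u}_Q$ under $Z(\hat M)$ and a principal $SL_2$ of $\hat M$. Let $L_Q$ be the multiset of pairs $(\lambda,n)$, one for each summand of central weight $\lambda\in\Lambda$ and dimension $n+1$. With Tate's local factors, put
$$d_Q=\prod_{L_Q}L(1+\tfrac n2,\chi^\lambda),\qquad \eta_{Q|P}=\prod_{L_P\smallsetminus L_Q}\gamma(-\tfrac n2,\chi^\lambda,\psi),\qquad \mathcal F_{Q|P}=\eta_{Q|P}J_{Q|P}.\tag{1.1}$$
This $\mathcal F_{Q|P}$ is the operator induced by the Fourier transform of [BK]. For unramified data, let $\varphi^0$ be the normalized spherical vector. The Gindikin–Karpelevich formula says that the basic function $d_P\varphi^0$ is preserved:
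$$\mathcal F_{Q|P}(d_P\varphi^0)=d_Q\varphi^0.\tag{1.2}$$

**The functionals.** Fix $P\in\mathcal P(M)$ and a Richardson element $A\in\mathfrak u_P(F)$, that is, one whose $P$-orbit is dense in $\mathfrak u_P$. An $\mathfrak{sl}_2$-triple through $A$ gives a cocharacter $\tau$ and a grading $\mathfrak h=\bigoplus\mathfrak h_i$ with $A\in\mathfrak h_{-2}$. By Lemma 2.1 below, $\tau$ takes values in $P$, and $\mathfrak l=\mathfrak p\cap\mathfrak h_1$ is Lagrangian in $\mathfrak h_1$ for the form $\kappa(A,[\cdot,\cdot])$. Put
$$\mathfrak u=\mathfrak l+\mathfrak h_{\ge2},\qquad U=\exp\mathfrak u,\qquad\psi_A(\exp X)=\psi(\kappa(A,X)).\tag{1.3}$$

Let $\mathfrak z$ be the center of $\mathfrak m$, and choose $z\in\mathfrak z(F)$ with centralizer $M$. Both $z$ and $A$ annihilate $\mathfrak u\cap\mathfrak p$, so $A+\mathfrak u^\perp$ meets $z+\mathfrak u_P=\mathrm{Ad}(U_P)z$. After conjugating $(A,\tau)$ by an element of $U_P(F)$, we may therefore assume
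$$\kappa(A,X)=\kappa(z,X)\qquad(X\in\mathfrak u).\tag{1.4}$$
Then $\psi_A$ is trivial on $U\cap Q$ for *every* $Q\in\mathcal P(M)$, and we define
$$\ell_Q(\varphi)=\int_{(U\cap Q)(F)\backslash U(F)}\varphi(u)\psi_A(u)^{-1}du\qquad(\varphi\in I_Q(\chi)).\tag{1.5}$$

The formula for the local coefficient has three ingredients.

**The Galois representations.** By Lemma 2.1 there is $u_Q\in U(F)$, unique modulo $U\cap Q$, with $A_Q=\mathrm{Ad}(u_Q)A\in\mathfrak u_Q$.

Let $\theta$ be simple for $Q$. A *line of class $\theta$* is a curve in $Q\backslash H$ of degree one for the fundamental line bundle dual to $\theta$, and of degree zero for the others. Since the tangent bundle is globally generated, the lines of class $\theta$ through $o_Q$ form a smooth projective variety $Z$ of dimension $N=\langle2\rho_Q,\theta\rangle-2$. It is embedded in $\mathbb P(\mathfrak h/\mathfrak q)$ by the tangent direction.

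The linear form $A_Q$ cuts out a hyperplane section $Z_A$. This section is smooth by Bertini's theorem, because the $Q$-orbit of $A_Q$ is dense. For $N$ odd, let $V(Q,\theta)$ be the semisimplification of the $\ell$-adic Galois representation
$$\ker\big(H^{N-1}(Z_A)\to H^{N+1}(Z)(1)\big)\big(\tfrac{N-1}2\big).\tag{1.6}$$
For $N$ even, put $V(Q,\theta)=0$. We fix an isomorphism $\bar{\mathbb Q}_\ell\simeq\mathbb C$.

**The Maslov constant.** The space $\mathfrak h/\mathfrak m$ is symplectic for $\omega(X,Y)=\kappa(z,[X,Y])$. The images $\mathcal L_P,\mathcal L_Q,\mathcal L_U$ of $\mathfrak p,\mathfrak q,\mathfrak u$ are Lagrangian; for $\mathfrak u$ see the proof of Lemma 2.1.

For a Lagrangian $\mathcal L$, let $\mathcal S(\mathcal L)$ be the Schrödinger model. It consists of the functions $\Phi$ on $\mathfrak h/\mathfrak m$ which are Schwartz modulo $\mathcal L$ and satisfy $\Phi(l+X)=\psi(-\frac12\omega(l,X))\Phi(X)$ for $l\in\mathcal L$. The intertwiner $\mathcal S(\mathcal L)\to\mathcal S(\mathcal L')$ is
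$$T\Phi(X)=\int_{\mathcal L'/\mathcal L\cap\mathcal L'}\Phi(l+X)\psi(\tfrac12\omega(l,X))\,dl .$$
Using the Haar measures chosen for $\ell_P$, $\ell_Q$ and $J_{Q|P}$, define $\varepsilon_{Q|P}$ by
$$T_{UQ}T_{QP}=\varepsilon_{Q|P}\,T_{UP}.\tag{1.7}$$
This constant is the Weil index of the Maslov form of the three Lagrangians, multiplied by a positive factor accounting for the measures [LV, Pe]. For data and Tamagawa measures over a number field, it equals $1$ at almost all places and satisfies the product formula [W].

**The $\gamma$-factors.** For $c\in F^*$ put $\psi_c(x)=\psi(cx)$, and let $w(c)$ be the Weil index of $x\mapsto\psi(cx^2/2)$. For a representation $\sigma$ of the Weil group put
$$\gamma_c(s,\sigma)=\frac{\gamma(s,\sigma,\psi_c)}{(\psi(c)w(c))^{\dim\sigma}}=\det\sigma(c)\Big(\frac{|c|^{s-1/2}}{\psi(c)w(c)}\Big)^{\dim\sigma}\gamma(s,\sigma,\psi).\tag{1.8}$$
Write $z(\lambda)=\kappa(z,d\lambda(1))$ for $\lambda\in\Lambda$. It is non-zero on $\Sigma_P$.

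**(1.9) Theorem.** *a) The representation $V(Q,\theta)$ has finite image, and its class $V_\theta$ depends only on $\pm\theta$.*

*b) The integrals (1.5) converge for $\chi$ in a cone and continue meromorphically. For every $Q\in\mathcal P(M)$ one has $\ell_Q\circ J_{Q|P}=C_{Q|P}(\chi)\,\ell_P$ on $I_P(\chi)$, where*
$$C_{Q|P}(\chi)=\varepsilon_{Q|P}\ \frac{\prod_{\theta\in\Sigma_P\smallsetminus\Sigma_Q}\gamma_{z(\theta)}(\frac12,\chi^\theta\otimes V_\theta)}{\prod_{(\lambda,n)\in L_P\smallsetminus L_Q}\gamma_{z(\lambda)}(-\frac n2,\chi^\lambda)}.\tag{1.10}$$

We call $C_{Q|P}$ the **degenerate local coefficient**.

**(1.11) Corollary.** *With products as in (1.10), put $m=\prod\theta(z(\theta))^{\dim V_\theta}\prod\lambda(z(\lambda))^{-1}$. Then*
$$\ell_Q\circ\mathcal F_{Q|P}=e\,\chi(m)\prod\gamma(\tfrac12,\chi^\theta\otimes V_\theta,\psi)\cdot\ell_P,$$
*where the constant $e$, given by (1.7) and (1.8), is independent of $\chi$. The operators $\mathcal F_{Q|P}$ and $C_{Q|P}^{-1}J_{Q|P}$ differ by a factor of the form $e'\chi(m')$ if and only if $V_\theta=0$ for all $\theta\in\Sigma_P\smallsetminus\Sigma_Q$.*

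**Proof.** The formula follows from (1.8) and (1.10). Suppose some $V_\theta\neq0$. If $F$ is archimedean, the product of $\gamma$-factors has poles. If $F$ is $p$-adic and all the $\chi^\theta$ are highly ramified, it is a monomial in the unramified twists of $\chi$ whose degree grows with the conductors. In neither case is it of the form $e'\chi(m')$. $\square$

## 2. Degenerate Whittaker functionals

In the next lemma $\mathfrak l$ may be any Lagrangian subspace of $\mathfrak h_1$. For $y=Qg$ put $\mathfrak q_y=\mathrm{Ad}(g)^{-1}\mathfrak q$, and let
$$Y_Q=\{y\in Q\backslash H: A\in\mathfrak q_y^\perp\}.$$
Call $y$ *relevant* if $\kappa(A,\mathfrak u\cap\mathfrak q_y)=0$.

**(2.1) Lemma.** *a) $Y_Q$ is finite and pointwise fixed by $\tau$. For $y\in Y_Q$, the space $\mathfrak q_y\cap\mathfrak h_1$ is Lagrangian.*

*b) The set of relevant $F$-points is the disjoint union of the orbits $yU(F)$, $y\in Y_Q(F)$.*

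*c) For $y\in Y_Q$, the closure of $yU$ contains no relevant point outside $yU$.*

**Proof.** The orbit $\mathcal O$ of $A$ has dimension $2\dim\mathfrak u_Q$, and it meets $\mathfrak u_Q$ in one dense $Q$-orbit, for every $Q\in\mathcal P(M)$ [CM, §7.1]. Hence $Y_Q$ is finite and homogeneous under the centralizer $H_A$. Being $\tau$-stable, it is pointwise fixed. The space $\mathfrak q_y$ is graded and maximal isotropic for $\kappa(A,[\cdot,\cdot])$, a form which pairs $\mathfrak h_i$ with $\mathfrak h_{2-i}$. This gives a).

Let $S$ be the Slodowy slice at $A$, so that $S\cap\overline{\mathcal O}=\{A\}$. By [GG, Lemma 2.1], the action map $U\times S\to A+\mathfrak u^\perp$ is an isomorphism. In particular (1.4) gives $\mathfrak u\cap\mathfrak m=0$. As $\dim\mathfrak u=\frac12\dim\mathcal O$, it follows that $\mathcal L_U$ is Lagrangian.

A point $y$ is relevant exactly when $A+\mathfrak u^\perp$ meets the nilradical $\mathfrak q_y^\perp\subset\overline{\mathcal O}$. This means that $\mathrm{Ad}(u)A\in\mathfrak q_y^\perp$ for some $u\in U(F)$. The orbits of distinct points of $Y_Q$ are distinct, since $\tau$ contracts $yU$ to $y$. This gives b).

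For the same reason the orbits of these points under $\exp\mathfrak h_{\ge1}$ are distinct. They have equal dimensions, since $H_A$ normalizes $\mathfrak h_{\geq1}$. So none meets the closure of another, and c) follows. $\square$

**(2.2) Reduction to global data.** Write $F=\mathbb F_v$ for a number field $\mathbb F$, taking $\mathbb F=\mathbb Q$ or $\mathbb Q(i)$ if $F$ is archimedean. The theorem is unchanged by the substitution $(\psi,A,z)\mapsto(\psi_c,c^{-1}A,c^{-1}z)$. So we may assume that $\psi$ is a component of a character of $\mathbb A/\mathbb F$.

Conjugation by $P(F)$ moves $\tau$ into $T$. The orbit of $A$ under the centralizer of $\tau$ in $P(F)$ is open in $\mathfrak u_P\cap\mathfrak h_{-2}$. Hence $(A,\tau)$ is $P(F)$-conjugate to a pair $(A_0,\tau_0)$ defined over $\mathbb F$. The theorem is invariant under conjugation by $M(F)$, so we may assume $(A,\tau)=\mathrm{Ad}(g)(A_0,\tau_0)$ with $g\in U_P(F)$.

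The pair $(z,g)$ is determined by $X=\mathrm{Ad}(g)^{-1}z$. This element runs over a Zariski open subset of the affine space $(\mathfrak z+\mathfrak u_P)\cap(A_0+\mathfrak u_0^\perp)$, in which the $\mathbb F$-points are dense. By Lemma 2.1, the point $Qg$ stays in one $U_0$-orbit as $X$ varies. Thus $V(Q,\theta)$ is constant, and after translation by $g$ the functional $\ell_Q$ changes only by a continuous scalar. The constant $\varepsilon_{Q|P}$ is also continuous, because the pairwise intersections of the three Lagrangians have constant dimension.

We may therefore assume that all the data are defined over $\mathbb F$, and we use Tamagawa measures. From now on $P$ and $Q$ denote arbitrary members of $\mathcal P(M)$.

At almost all places $v$ the data have good reduction, and the geometric statements used in this paper remain true over the residue field $k_v$ and its extensions. For the rest of this section we also allow $\mathbb F$ to be the function field of a curve over a finite extension of such a $k_v$, with constant data.

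For $y\in Y_Q(\mathbb F)$ choose a rational representative $g$. Define $\ell_{Q,y}(\varphi)$, locally or adelically, as the integral of $\varphi(gu)\psi_A(u)^{-1}$ over $(U\cap g^{-1}Qg)\backslash U$. For $y=Qu_Q$, this is $\ell_Q$ adelically and a multiple of $\ell_Q$ locally.

Let $E(\varphi)$ be the Eisenstein series of $\varphi\in I_Q(\chi)$, where $\chi$ is a Hecke character. In the cone of absolute convergence, unfolding and Lemma 2.1 give
$$\int_{U(\mathbb F)\backslash U(\mathbb A)}E(u,\varphi)\psi_A(u)^{-1}du=\sum_{y\in Y_Q(\mathbb F)}\ell_{Q,y}(\varphi).\tag{2.3}$$
In particular, the local integrals converge absolutely there. We shall use that $E$ is meromorphic, is rational over function fields, and satisfies $E(\varphi)=E(J_{Q|P}\varphi)$. See [BL], and [La] for smooth vectors.

At a finite place, a *regular section* is a combination of flat sections whose coefficients are Laurent polynomials in the unramified twist.

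**(2.4) Lemma.** *At a finite place, $\ell_{Q,y}$ takes regular sections to Laurent polynomials. There are regular sections $\varphi_y$ with $\ell_{Q,y'}(\varphi_y)=\delta_{yy'}$.*

**Proof.** The boundary of $yU$ consists of irrelevant points, so none of its orbits carries a $(U,\psi_A)$-equivariant distribution. By [BZ, 6.9 and 6.15], the twisted coinvariants of the regular sections over this boundary vanish.

Hence the $\psi_A^{-1}$-average of a regular section over a large compact open subgroup of $U(\mathbb F_v)$ has compact support on $yU(\mathbb F_v)$. Averaging does not change $\ell_{Q,y}$, which proves the first assertion. For the second, take $\varphi_y$ supported near $y$ and use Lemma 2.1 c). $\square$

**(2.5) Proposition.** *Each adelic $\ell_{P,y}$ continues meromorphically. There is a bijection $y\mapsto y'$ from $Y_P(\mathbb F)$ to $Y_Q(\mathbb F)$, independent of $\chi$, such that $\ell_{Q,y'}\circ J_{Q|P}=\ell_{P,y}$. At each finite place, the corresponding local functionals are proportional, with a ratio which is rational in $\chi_v$.*

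**Proof.** Putting $\varphi_y$ at one finite place isolates one term of (2.3). This gives the continuation. The functional equation of $E$ gives
$$\sum_y\ell_{P,y}=\sum_{y'}\ell_{Q,y'}\circ J_{Q|P}.$$

Factor $I_P(\chi)$ into the components at two finite places and the rest. For generic $\chi$, each side has the form $\sum a_i\otimes b_i\otimes c_i$. Each of the three families $(a_i)$, $(b_i)$, $(c_i)$ is linearly independent, by Lemma 2.4 and the generic invertibility of $J_{Q|P}$.

Such a decomposition is unique up to order. Indeed, contracting the third factor yields the span of the $a_i\otimes b_i$, and the only pure tensors in that span are the multiples of the $a_i\otimes b_i$.

So the terms match under a bijection. By analytic continuation, one bijection serves for a whole connected family of characters. It is determined by the local relation at any one finite place. Two Hecke characters are both unramified at some place, so the bijection is the same for all families. $\square$

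## 3. Highly ramified characters

Let $F=\mathbb F_v$ be a $p$-adic completion of the number field. For $t\in F^*$ choose a character $\chi_t$ of $M_{ab}(F)$ with
$$\chi_t(\exp X)=\psi(t^{-2}\kappa(z,X))$$
on a small lattice in $\mathfrak m$ that is independent of $t$. Fix a quasi-character $\xi$, put $\chi=\chi_t\xi$, and let $t\to0$. All statements below are uniform under unramified twists of $\xi$.

By a *scaling factor* we mean an expression
$$|t|^a\,\chi(\mu(t))\,\psi((1-t^{-2})b),\tag{3.1}$$
where $a\in\mathbb R$, $\mu\in\Lambda$ and $b\in F$ are independent of $t$ and $\xi$.

Let $\ell_Q^t$ be the integral (1.5) with $\psi$ replaced by $\psi_{t^{-2}}$. The cocharacter $\tau_Q=u_Q\tau u_Q^{-1}$ takes values in $Q$ and normalizes $U$. Conjugating the variable of integration by $\tau_Q(t)$ gives
$$\ell^t_Q=|t|^{a_Q}\chi(\tau_Q(t))\,\psi\big((1-t^{-2})\kappa(A,\log u_Q)\big)\ \ell_Q\circ\pi(\tau(t))^{-1}\tag{3.2}$$
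for some real $a_Q$.

For $\Phi\in\mathcal S(\mathcal L_P)$, let $\Phi_t\in I_P(\chi)$ be the function supported on $PU_{\bar P}$ with $\Phi_t(\exp tX)=\Phi(X)$ for $X\in\mathfrak u_{\bar P}$. We use the same notation for $Q$.

**(3.3) Lemma.** *There are integers $d,d'$, independent of $t$ and $\xi$, such that for small $t$*
$$J_{Q|P}\Phi_t=|t|^d(T_{QP}\Phi)_t,\qquad\ell_P^t(\Phi_t)=|t|^{d'}T_{UP}\Phi(0).$$

**Proof.** Let $X=X_1+X_2\in\mathfrak p\oplus\mathfrak u_{\bar P}$ range over a compact set. Write $\exp tX=\exp Y_1\exp Y_2$ with $Y_1\in\mathfrak p$ and $Y_2\in\mathfrak u_{\bar P}$. The Campbell–Hausdorff formula gives $Y_2=tX_2+O(t^2)$ and
$$\kappa(z,Y_1)=t\kappa(z,X)-\tfrac12t^2\omega(X_1,X_2)+O(t^3).$$
Therefore, for small $t$,
$$\Phi_t(\exp tX)=\psi(t^{-1}\kappa(z,X))\,\Phi(X).\tag{3.4}$$

The support of $\Phi_t$ lies within distance $O(t)$ of $o_P$, and $o_PU$ is a locally closed submanifold. So only elements $\exp tX$ with $X$ bounded contribute to $\ell^t_P(\Phi_t)$. The second formula now follows from (3.4) and (1.4).

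In the same way, (3.4) proves the first formula at the points $\exp tX$ with $X$ bounded. It remains to show that $J_{Q|P}\Phi_t$ is supported within distance $O(t)$ of $o_Q$.

By (3.4) there is a lattice $\mathfrak L\subset\mathfrak h$, independent of $t$, such that $\Phi_t$ transforms under $\exp t\mathfrak L$ by the character $\exp tX\mapsto\psi(t^{-1}\kappa(z,X))$. The same holds for $J_{Q|P}\Phi_t$. Suppose this function is non-zero at a point $k$ of the maximal compact subgroup. Comparing the two characters of $Q\cap k\exp(t\mathfrak L)k^{-1}$ shows that the linear form $z-\mathrm{Ad}(k)z$ is $O(t)$ on $\mathfrak q$, uniformly in $k$.

That form vanishes on $\mathfrak q$ only if $\mathrm{Ad}(k)z\in z+\mathfrak u_Q=\mathrm{Ad}(U_Q)z$, that is, only if $k\in Q$. Its derivative transverse to $Q$ is injective, since $\mathrm{ad}\,z$ is invertible on $\mathfrak h/\mathfrak q$. By compactness, $Qk$ lies within $O(t)$ of $o_Q$. $\square$

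Choose $\Phi$ with $T_{UP}\Phi(0)\ne0$. By the lemma and (1.7), there is an integer $a$ such that
$$\ell_Q^t(J_{Q|P}\Phi_t)=|t|^{a}\,\varepsilon_{Q|P}\,\ell_P^t(\Phi_t)\neq0.\tag{3.5}$$

By Proposition 2.5 and (3.2), the distribution $\ell^t_Q\circ J_{Q|P}$ is supported on the closure of a single orbit $yU$, independent of $t$. The supports of the $\Phi_t$ shrink to $o_P$, so Lemma 2.1 c) gives $o_P\in yU$.

Thus the bijection of Proposition 2.5 matches the orbits of the two base points. Consequently $\ell_Q\circ J_{Q|P}=\ell_P$ adelically, and the local coefficient $C_{Q|P}$ exists at every finite place.

Let $r_v(\chi)$ be the left side of (1.10) divided by its right side. For the moment, the $V_\theta$ may be any self-dual Artin representations.

**(3.6) Proposition.** *There is a scaling factor which equals $r_v(\chi_t\xi)$ for each $\xi$ and all sufficiently small $t$.*

**Proof.** By (3.2) and (3.5), the quotient $C_{Q|P}/\varepsilon_{Q|P}$ is a scaling factor.

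Put $c=z(\lambda)$. Then $\gamma(s,\chi^\lambda,\psi_c)$ is the integral of $\chi^\lambda(x)^{-1}|x|^{-s}\psi(cx)$ for the measure self-dual with respect to $\psi_c$. The only critical point is $x=t^{-2}$. Substituting $x=t^{-2}\exp(ty)$ gives
$$\gamma(s,\chi^\lambda,\psi_c)=|t|^{2s-1}\chi^\lambda(t^2)\,\psi(ct^{-2})\,w(c).$$
So $\gamma_c(s,\chi^\lambda)$ is a scaling factor.

By Deligne's formula for highly ramified twists [D1, 4.16],
$$\gamma(s,\chi^\lambda\otimes V,\psi_c)=\det V(t^2)\,\gamma(s,\chi^\lambda,\psi_c)^{\dim V}.$$
For self-dual $V$ we have $\det V(t^2)=1$, and the proposition follows. $\square$

## 4. The basic function

For unramified $\chi$ write $x^\lambda=\chi^\lambda(\varpi)$. Let $O$ be the ring of integers and $q$ the order of the residue field.

**(4.1) Proposition.** *For almost all $v$ there are matrices $\Phi_{Q,\theta}$ of finite order, possibly of size zero, such that*
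$$\ell_Q(d_Q\varphi^0)=\prod_{\theta\in\Sigma_Q}\det(1-q^{-1/2}x^\theta\Phi_{Q,\theta})^{-1}.$$
*If $\theta$ is simple for $Q$, then $\Phi_{Q,\theta}$ has the same eigenvalues as Frobenius on $V(Q,\theta)$.*

We study $W(x)=\ell_{Q,y}(\varphi^0)$ for every rational $y\in Y_Q$. The field $F$ is either $\mathbb F_v$ or $k((\varpi))$, where $k$ is a finite extension of $k_v$ and the data are constant. Conjugating the data, we assume that $y=o_Q$ and that $\tau$ takes values in $T$. Condition (1.4) is not used in this section.

Put $U^-=U_{\bar Q}\cap\exp\mathfrak h_{\ge2}$ and $K=H(O)$, and let $K_i$ be the congruence subgroup of level $\varpi^i$.

**Step 1. Reduction to a finite sum.** Consider the function
$$X\mapsto\int_{U^-(F)}\varphi^0(u\exp X)\psi_A(u)^{-1}du\qquad(X\in\mathfrak h_1).$$
It transforms as in the Schrödinger model of the Lagrangian $\mathfrak q\cap\mathfrak h_1$, and it is fixed by the self-dual lattice $\mathfrak h_1(O)$. So it is supported on $\mathfrak q\cap\mathfrak h_1+\mathfrak h_1(O)$. Its integral over $\mathfrak l/\mathfrak l\cap\mathfrak q$, which is $W$, therefore equals its value at $0$. We may thus take $\mathfrak l=\mathfrak q\cap\mathfrak h_1$ in computing $W$.

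Put $a=\tau(\varpi)$. We claim that
$$W(x)=\int_{a^{-1}U^-(O)a}\varphi^0(u)\psi_A(u)^{-1}du.\tag{4.2}$$
Conjugation by $a$ replaces $\varphi^0$ by $f=\pi(a)\varphi^0$ and $\psi_A$ by $\psi'=\psi_{\varpi^{-2}A}$. Let $f_1$ be the part of $f$ supported on the points of $Q\backslash H$ whose reduction is irrelevant.

Since $K_2=(K_2\cap U)(K_2\cap aKa^{-1})$, the $\psi'^{-1}$-average $f_2$ of $f_1$ over $U(O)$ is $K_2$-invariant. Let $g\in K$ have irrelevant reduction. Choose $X\in\mathfrak u(O)$ such that $\mathrm{Ad}(g)X\in\mathfrak q$ modulo $\varpi$ and $\kappa(A,X)$ is a unit. For $c\in O$, the element $g\exp(c\varpi X)$ lies in $(Q\cap K)gK_2$, whereas $\psi'$ is non-trivial on $\exp(O\varpi X)$. Hence $f_2=0$.

So only points with relevant reduction contribute. By Lemma 2.1 c) over the residue field, those in $o_QU^-(F)$ form $o_QU^-(O)$. This proves (4.2).

Thus $W$ is a polynomial in the $x^\lambda$, $\lambda\in\Lambda_Q^+$, with constant term $1$ and with degree bounded independently of the field. Its coefficients are exponential integrals over definable sets. For large residue characteristic, such integrals depend only on the residue field, by the transfer principle of [CL, §9]. We may therefore assume $F=k((\varpi))$.

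In this case $W$ is the same for all $\psi$ of conductor $O$. Indeed, scaling $\psi$ by an element of $1+\varpi O$ is absorbed by $\tau(O^*)$, and scaling by an element of $k^*$ is absorbed by an automorphism $\varpi\mapsto c\varpi$.

Let $k_i$ be the extension of $k$ of degree $i$, and let $R_i$ be the function $d_QW$ for $k_i((\varpi))$. Define $\mathrm{ev}_i:\mathbb Z[\mathbb C^*]\to\mathbb C$ by $[\alpha]\mapsto\alpha^i$.

Represent the cosets of $U^-(O)$ in (4.2) by elements of $U^-(k_i[\varpi^{-1}])$ with constant term $1$. Each coefficient then becomes an exponential sum on a $k$-variety. By the Grothendieck trace formula, $R_i=\mathrm{ev}_i\mathbf R$ for a quotient $\mathbf R$ of two polynomials over $\mathbb Z[\mathbb C^*]$ with constant term $1$. There is a unique formal expansion
$$\mathbf R=\prod_{\lambda\in\Lambda_Q^+\smallsetminus0}\ \prod_\alpha(1-[\alpha]x^\lambda)^{-m(\lambda,\alpha)},\qquad m(\lambda,\alpha)\in\mathbb Z,\tag{4.3}$$
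with finitely many $\alpha$ for each $\lambda$. By [D2], every $|\alpha|$ lies in $q^{\frac12\mathbb Z}$. Möbius inversion, applied to $\log\mathbf R$, shows that $\sum_\alpha|m(\lambda,\alpha)|$ and the $|\alpha|$ which occur grow at most exponentially in $\lambda$.

**Step 2. Elliptic curves.** Let $\mathcal E$ be an elliptic curve over $k_i$, with zeta function $\zeta_{\mathcal E}$. An invariant differential gives a global character $\psi$ of conductor $O_v$ at every place. By (4.3), the adelic value of $\ell_{Q,y}(d_Q\varphi^0)$ is
$$R_{\mathcal E,Q,y}(x)=\prod_vR_{i\deg v}(x^{\deg v})=\prod_{\lambda,\alpha}\zeta_{\mathcal E}(\alpha^ix^\lambda)^{m(\lambda,\alpha)}.\tag{4.4}$$
By Proposition 2.5, (1.2) and the functional equation of $\zeta_{\mathcal E}$, there is $y'\in Y_{\bar Q}(k_i)$ such that
$$R_{\mathcal E,Q,y}=R_{\mathcal E,\bar Q,y'}\tag{4.5}$$
as rational functions.

We now bound the denominator of this function. Take a Borel subgroup $B$ with $T\subset B\subset Q$. The Eisenstein series has no cuspidal components except along $B$, so it is holomorphic wherever its constant term along $B$ is [MW2, I.3.4].

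That constant term is a sum over the Weyl elements $w$ which keep the positive roots of $M$ positive. On $\varphi^0$ the term of $w$ has the coefficient
$$c_w=\prod_{\beta>0,\ w\beta<0}\frac{L(-h_\beta,\chi^{\beta^\vee})}{L(1-h_\beta,\chi^{\beta^\vee})},\qquad h_\beta=\langle\rho_{B\cap M},\beta^\vee\rangle.$$
The cancellation in $c_w$ is governed by the principal $SL_2$ (cf. [BK, He]). Let $n(\lambda,j)$ count the $\beta$ in this product with $\beta^\vee\mapsto\lambda$ and $h_\beta=j$. The exponent of $L(1-j,\chi^\lambda)$ in $c_w$ is $n(\lambda,j-1)-n(\lambda,j)$.

The root spaces of these $\beta^\vee$ span a subspace of $\hat{\mathfrak u}_Q$ which is stable under the lowering operator. Hence $n(\lambda,j)-n(\lambda,j-1)$ is at most the dimension of the space of lowest weight vectors of weight $(\lambda,2j)$. That dimension is the exponent of $L(1-j,\chi^\lambda)$ in $d_Q$. So $d_Qc_w$ is a product of zeta functions with non-negative exponents.

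To isolate the term $y$ in (2.3), put $\varphi_y$ at the origin of $\mathcal E$. This introduces only local factors at that place and the poles of the local rank one intertwining operators. Hence there is a finite product $\mathbf D$ of factors $1-[q^j]x^\lambda$, with $j\in\frac12\mathbb Z$ and $\lambda\in\Lambda_Q^+\smallsetminus0$, such that $(\mathrm{ev}_i\mathbf D)R_{\mathcal E,Q,y}$ is a Laurent polynomial for all $i$ and $\mathcal E$.

Let $\delta$ be the sum of the $\lambda$ occurring in $\mathbf D$. Expanding each side of (4.5) in its own cone shows that the exponents of this Laurent polynomial lie in
$$\Omega=\Lambda_Q^+\cap(\delta-\Lambda_Q^+).$$
This finite set is independent of $i$ and $\mathcal E$.

**Step 3. The product (4.3) is finite, and $m\ge0$.** With an indeterminate $b$, form the power series
$$\Theta(b,x)=\mathbf D\prod_{\lambda,\alpha}\left(\frac{1-b[\alpha]x^\lambda+[q\alpha^2]x^{2\lambda}}{(1-[\alpha]x^\lambda)(1-[q\alpha]x^\lambda)}\right)^{m(\lambda,\alpha)}.$$
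For $\mu\notin\Omega$, its coefficient of $x^\mu$ is a polynomial in $b$. By Step 2, the image of this polynomial under $\mathrm{ev}_i$ vanishes at the Frobenius trace of every elliptic curve over $k_i$.

Every integer prime to $q$ of absolute value at most $2q^{i/2}$ is such a trace [Wa]. So the image is zero for all large $i$. By Vandermonde's determinant, the coefficient itself is zero. Thus $\Theta$ is a polynomial.

Apply $\mathrm{ev}_1$, and fix $x$ small and such that the numbers $\alpha x^\lambda$ are pairwise distinct. By the growth estimate of Step 1, the product converges to a meromorphic function of $b\in\mathbb C$. This function agrees with a polynomial for $|b|\le1$, and hence everywhere.

Its order at $b=(\alpha x^\lambda)^{-1}+q\alpha x^\lambda$ is $m(\lambda,\alpha)$, and these points are pairwise distinct. So all the $m(\lambda,\alpha)$ are non-negative, and almost all are zero.

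**Step 4. The factors which occur.** Since $W$ is a polynomial, $\prod(1-\alpha x^\lambda)^{m(\lambda,\alpha)}$ divides $d_Q^{-1}$. So if $m(\lambda,\alpha)>0$, then $\lambda=j\theta$ with $\theta\in\Sigma_Q$, and there is $(j'\theta,n)\in L_Q$ such that
$$\alpha=(\text{root of unity})\cdot q^{-r},\qquad r=(1+\tfrac n2)\,j/j'.\tag{4.6}$$
As $r$ is positive and lies in $\frac12\mathbb Z$, we have $r\ge\frac12$. The same holds for $(\bar Q,y')$.

Take $\mathcal E$ ordinary over $k$, with Frobenius eigenvalue $\beta$. Then $\beta/|\beta|$ is not a root of unity, so the zero $\alpha\beta x^\lambda=1$ of (4.4) is not cancelled by a pole. On this hypersurface $|x^\lambda|=q^{r-1/2}\geq1$. By (4.5), each of its components is also a zero of the product for $\bar Q$, which forces $|x^\lambda|\le1$. Hence $r=\frac12$, and
$$j'=j(n+2).\tag{4.7}$$

Choosing a parabolic subgroup for which $\theta$ is simple, we see that $j'$ is the coefficient of a simple root in a root of $\hat H$. So $j'\le6$, and $j\ge2$ would require $j'\in\{4,6\}$ and $n\le1$.

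Levels $4$ and $6$ of a maximal parabolic subalgebra occur only in types $F_4$, $E_7$, $E_8$. As modules for the Levi factor they are
$$\mathbb C^3,\quad\mathbb C^5,\quad\mathbb C^7,\quad\wedge^2\mathbb C^5,\quad\mathbb C^3\otimes\mathbb C^5,$$
where $\mathbb C^a$ is the standard module of a factor $SL_a$. In each of them every summand for the principal $SL_2$ has $n\geq2$. So $j=1$, which proves the product formula of Proposition 4.1.

**Step 5. Simple $\theta$.** Put $\sigma=\varpi^{-1}$. An element $u\in U_{\bar Q}(k[\sigma])$ with $u(0)=1$ defines a map $\mathbb P^1\to Q\backslash H$, whose degree in $\Lambda$ is the Iwasawa component of $u$.

A map of degree $\theta$ is an isomorphism onto a line of class $\theta$ through $o_Q$. Such a line has exactly one point outside the big cell. So these maps are indexed by their tangent vectors $\mathbf v\ne0$ at $\sigma=0$, which run over the cone on $Z$. Write them as
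$$u_{\mathbf v}(\sigma)=u_{\sigma\mathbf v}(1)=\exp\sum_{i\geq1}\sigma^i\mathbf v_i,\qquad\mathbf v_1=\mathbf v.$$
The map $\mathbf v\mapsto u_{\mathbf v}(1)$ is a $T$-equivariant morphism on the total space of $\mathcal O_Z(-1)$.

If $\mathbf v\in\mathfrak h_{\ge2}$, then $c^{-2}\mathrm{Ad}(\tau(c))\mathbf v$ has a limit in that space as $c\to0$. This forces $\mathbf v_i\in\mathfrak h_{\ge2i}$. Therefore $u_{\mathbf v}\in U^-$ exactly when $\mathbf v\in\mathfrak h_{\ge2}$, and then $\kappa(A,\log u_{\mathbf v})=\sigma\kappa(A,\mathbf v)$.

Let $Z^{\ge2}\subset Z$ and $Z_A^{\geq2}\subset Z_A$ be the sets of directions lying in $\mathfrak h_{\ge2}$. Summing over the non-zero vectors in each direction, we find that the coefficient of $x^\theta$ in $W$ is
$$q^{-(N+2)/2}\big(q\,\#Z_A^{\ge2}(k)-\#Z^{\ge2}(k)\big).\tag{4.8}$$

The superscripts may be removed. Indeed, $Z\smallsetminus Z^{\ge2}$ is the union of the Białynicki-Birula cells of the $\tau$-fixed components of weights $i<2$. Such a component lies in the smooth divisor $Z_A$, whose normal bundle there has weight $2-i>0$. So its cell in $Z$ has $q$ times as many points as its cell in $Z_A$.

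Now use (4.8) over every $k_i$, and compare the terms of absolute value $q^{-1/2}$ in the coefficient of $x^\theta$ in $\mathbf R$. The factor $d_Q$ contributes none. By purity [D2] and the weak Lefschetz theorem, $\sum_\alpha m(\theta,\alpha)[\alpha]$ is $(-1)^{N+1}[q^{-N/2}]$ times the class of the Frobenius module
$$\ker\big(H^{N-1}(Z_A)\to H^{N+1}(Z)(1)\big).$$
For $N$ odd, this is the last assertion of the proposition. For $N$ even, both sides vanish because $m\ge0$. $\square$

## 5. Proof of the theorem

We return to the number field $\mathbb F$.

**The representations $V_\theta$.** By purity, the characteristic polynomials of Frobenius on $V(Q,\theta)$ have rational coefficients. By Proposition 4.1 their roots are roots of unity, so only finitely many polynomials occur. By Chebotarev's theorem, the character of $V(Q,\theta)$ is locally constant and rational. Hence $V(Q,\theta)$ is a self-dual Artin representation.

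Let $P$ and $Q$ be adjacent, with $\Sigma_P\smallsetminus\Sigma_Q=\{\theta\}$. At a finite place, $J_{Q|P}$ is a product of rank one operators whose parameters depend only on $\chi^\theta$. In each family of unramified twists, it is therefore regular and invertible outside finitely many hypersurfaces $\chi^\theta=\mathrm{const}$. By Lemma 2.4, the zeros and poles of $C_{Q|P}$ lie on such hypersurfaces.

At almost all $v$, (1.2) gives, for unramified $\chi$,
$$\eta_{Q|P}C_{Q|P}=\ell_Q(d_Q\varphi^0)/\ell_P(d_P\varphi^0).\tag{5.1}$$
So $\Phi_{P,\mu}$ and $\Phi_{Q,\mu}$ have the same eigenvalues for every $\mu\in\Sigma_P\cap\Sigma_Q$.

A minimal gallery between two chambers on the same side of a wall does not cross that wall. By Chebotarev's theorem again, $V(Q,\mu)$ is therefore the same representation $V_\mu$ for all $Q$ in which $\mu$ is simple. Moreover, for all $Q$ and almost all $v$,
$$\ell_Q(d_Q\varphi^0)=\prod_{\mu\in\Sigma_Q}L(\tfrac12,\chi^\mu\otimes V_\mu).\tag{5.2}$$

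The Euler product of (5.2) is meromorphic by Brauer's theorem. Dividing the adelic functionals by their finite parts, we see that the archimedean parts continue meromorphically. They also satisfy a scalar functional equation, whose coefficient depends only on $\chi_\infty$.

**A product formula.** Both sides of (1.10) are multiplicative along minimal galleries, so we keep $P$ and $Q$ adjacent. Let $r_v$ be the ratio of the two sides, as in Section 3, and let $r_\infty$ be the ratio for all the archimedean places together. At almost all $v$, (5.1) and (5.2) give, for unramified $\chi_v$,
$$r_v(\chi_v)=L(\tfrac12,\chi_v^{-\theta}\otimes V_{-\theta})\big/L(\tfrac12,\chi_v^{-\theta}\otimes V_\theta).\tag{5.3}$$

Let $\nu\in X^*(M_{ab})$ satisfy $\langle\nu,\theta\rangle<0$. Combine the adelic identity $\ell_Q\circ J_{Q|P}=\ell_P$ with the functional equations of Artin–Hecke $L$-functions and with the product formulas for $\varepsilon_{Q|P}$, $\psi(c)$ and $w(c)$. For every Hecke character $\chi$ we obtain
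$$r_\infty(\chi_\infty|\nu|^s)\prod_{v<\infty}r_v(\chi_v|\nu|_v^s)=1.\tag{5.4}$$
By (5.3), the product converges absolutely for $\mathrm{Re}(s)\gg0$.

**(5.5) Lemma.** *For each finite $v$ there are $e_v\in\mathbb C^*$ and $m_v\in M_{ab}(\mathbb F_v)$ such that $r_v(\chi)=e_v\chi(m_v)$ for all $\chi$.*

**Proof.** Let $\mathcal X$ be the group of Hecke characters of finite order which are trivial at infinity. By the Grunwald–Wang theorem [AT, Ch. X], local characters of finite order prescribed at finitely many finite places are the components of some member of $\mathcal X$.

By (5.4), the product $\prod_{v<\infty}r_v(\chi_v|\nu|^s)$ is independent of $\chi\in\mathcal X$. Its factor over a rational prime $p$ is a rational function of $p^{-s}$, of the form $1+O(p^{-s})$ for almost all $p$. By uniqueness of Dirichlet series expansions, each of these factors is independent of $\chi$ up to a constant.

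Prescribe $\chi_v=\xi$, and $\chi_{v'}=1$ at the other places over $p$. Then $r_v(\xi|\nu|^s)/r_v(|\nu|^s)$ is independent of $s$, for every $\xi$ of finite order.

As a function of an unramified character $\chi_0$, the quotient $r_v(\xi\chi_0)/r_v(\chi_0)$ is a monomial times a rational function of $x^\theta$. It is constant along every $\nu$ in a half-space. Hence it is a constant $\varrho_v(\xi)$.

Taking $\xi$ unramified shows that the divisor of $r_v$ on the torus of unramified characters is invariant under all torsion points. So the divisor is empty, and $r_v$ is a monomial on this torus. Put $e_v=r_v(1)$ and extend $\varrho_v$ to all characters as $r_v/e_v$. Then
$$\varrho_v(\chi\chi')=\varrho_v(\chi)\varrho_v(\chi')\tag{5.6}$$
whenever one of the two characters is unramified. By (5.3), $\varrho_v$ is trivial on unramified characters for almost all $v$. By (5.4), $\prod_v\varrho_v(\chi_v)=1$ for $\chi\in\mathcal X$.

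Now let $\xi,\xi'$ be of finite order. Choose $\chi\in\mathcal X$ with $\chi_v=\xi$. Then choose $\chi'\in\mathcal X$ with $\chi'_v=\xi'$, trivial at the other places where $\chi$ ramifies. Equation (5.6) holds for $\chi,\chi'$ at all places other than $v$, and hence also at $v$.

So $\varrho_v$ is multiplicative, and it is algebraic on the unramified characters. By Pontryagin duality it is evaluation at a point $m_v$. $\square$

Comparing the lemma with (5.3) gives $V_{-\theta}\simeq V_\theta$. This completes part a) of Theorem 1.9.

Next compare the lemma with Proposition 3.6. For each $\xi$ and all small $t$,
$$e_v\,(\chi_t\xi)(m_v)=|t|^a(\chi_t\xi)(\mu(t))\,\psi((1-t^{-2})b).$$
Dividing by the case $\xi=1$ gives $\xi(m_v)=\xi(\mu(t))$. Unramified $\xi$ force $\mu=0$, and then arbitrary $\xi$ force $m_v=1$. Thus $e_v=|t|^a\psi((1-t^{-2})b)$ for all small $t$. This requires $a=0$ and $b=0$, so $e_v=1$.

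Hence $r_v=1$ at every finite place, and (5.4) gives $r_\infty(\chi_\infty)=1$ for all Hecke characters $\chi$. For $\mathbb F=\mathbb Q$ or $\mathbb Q(i)$, every quasi-character at the one archimedean place is such a $\chi_\infty$. By (2.2), Theorem 1.9 is proved. $\square$

## 6. The doubling method and other examples

By (4.7) and (5.2), $V_\theta=0$ unless $((n+2)\theta,n)\in L_P$ for some $n\geq0$. In particular, the two normalizations agree up to an elementary factor for all parabolic subgroups of $SL_n$. The same holds for Borel subgroups, where (1.10) is the usual local coefficient of a principal series.

**(6.1) The group $SL_2$.** Take for $\kappa$ the trace form, start from $A=aE_{12}$, and put $c=z(\theta)$. With self-dual measures, direct calculation gives
$$C_{\bar P|P}=|c|^{1/2}|a|^{-1}\psi(c)\,\gamma(0,\chi^\theta,\psi_c)^{-1},\qquad\varepsilon_{\bar P|P}=|c|^{1/2}|a|^{-1}w(c)^{-1},$$
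in agreement with (1.10).

**(6.2) Orthogonal groups.** For a Siegel parabolic subgroup of $Spin_{2n}$, the variety $Z$ is the Grassmannian of planes in $n$-space. Its dimension is even, so $V_\theta=0$. For $n$ even, $\ell_P$ and $\ell_{\bar P}$ are the functionals of [LR] up to translation and an elementary factor. This accounts for the absence of a correction in the orthogonal case of [Sh3, (5.37)].

**(6.3) Symplectic groups.** For the Siegel parabolic subgroup of $Sp_{2n}$,
$$L_P=\{(\theta,n-1)\}\cup\{(2\theta,2n-4i):1\le i\le n/2\}.$$
The element $A$ is given by an invertible symmetric matrix $B$. The variety $Z$ is $\mathbb P^{n-1}$ in its Veronese embedding, and $Z_A$ is the quadric defined by $B$.

So $V_\theta=0$ for $n$ odd. For $n$ even, $V_\theta$ is the quadratic character attached to $(-1)^{n/2}\det B$. When this character is trivial and $\chi^\theta=|\cdot|^s$, the Artin factor in Corollary 1.11 is the correction $\gamma(s+\frac12,\psi)$ of [Sh3, (5.37)].

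**(6.4) The group $G_2$.** For the Heisenberg parabolic subgroup,
$$L_P=\{(\theta,1),(2\theta,0),(3\theta,1)\}.$$
Here $A$ is a binary cubic form, $Z$ is a twisted cubic, and $Z_A$ is the spectrum of the cubic étale algebra of $A$. Thus $V_\theta$ is the permutation representation on three points with its trivial summand removed. It is irreducible when the algebra is a non-Galois field. Formula (5.2) is in this case the unramified calculation of [JR], and (1.10) gives the corresponding local functional equation for every character and every local field of characteristic zero.
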